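\documentclass{article}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\gain}{\mathrm{gain}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\hC}{\widehat{C}}
\newcommand{\one}{\mathbf{1}}

\title{The Effective Dimension of Learning $k$-Means}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A learner receives $n$ independent samples from an unknown distribution on the unit ball of $\R^d$ and must output $k$ centers whose $k$-means cost is close to optimal. How the best achievable error depends on $k$ and $d$ has been open since the work of Bartlett, Linder and Lugosi (1998). Results on random projections suggest that a problem with $k$ centers should behave as if its dimension were $\min\{d,\log k\}$. We show that this is exactly right. For all $n,d\ge1$ and $k\ge2$, the minimax excess risk is, up to universal constant factors,
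\[
k^{-2/d}\,\min\Bigl\{1,\sqrt{k\min\{d,\log k\}/n}\Bigr\}.
\]
In high dimension the rate is therefore $\sqrt{k\log k/n}$, and the previous lower bound $\sqrt{k/n}$ cannot be attained. In low dimension we improve both the upper and the lower bound. Our hard instances also show that Euclidean $k$-means has no coresets of size $O(k)$, even for a fixed accuracy.
\end{abstract}

\section{Introduction}\label{sec:intro}
In statistics and in lossy compression, $k$-means is run on a sample and the resulting centers are then used on fresh data. The problem can be formalized as follows. A \emph{codebook} is a nonempty set $C\subset\R^d$ of at most $k$ centers. Its loss at a point $x$ and its risk under a distribution $P$ are
\[
\ell_C(x)=\min_{c\in C}\|x-c\|^2,\qquad P\ell_C=\int\ell_C\,dP .
\]
Let $\OPT_k(P)$ be the least risk of a codebook. A learner, possibly randomized, maps $n$ independent samples from $P$ to a codebook $\hC$. The \emph{minimax excess risk}, also called the minimax distortion redundancy, is
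\begin{equation}\label{eq:minimax}
\calE(n,k,d)=\inf_{\hC}\,\sup_P\ \bigl(\E\,P\ell_{\hC}-\OPT_k(P)\bigr),
\end{equation}
where $P$ ranges over all distributions on the unit ball of $\R^d$.

Bartlett, Linder and Lugosi~\cite{BLL98} proved that for $k\ge3$ and large $n$,
\[
\sqrt{k^{1-4/d}/n}\ \lesssim\ \calE(n,k,d)\ \lesssim\ \sqrt{d\,k^{1-2/d}\log n/n},
\]
and left open the correct dependence on $k$ and $d$. Much of the later work sought upper bounds that do not involve $d$. The best of these is $O(\sqrt{k\log k/n})$, due to Cohen-Addad, Lattanzi and Schwiegelshohn~\cite{CLS25}. To our knowledge, the order of the lower bound has not been improved.

The quantity $\log k$ also appears in dimensionality reduction. Izzo, Silwal and Zhou~\cite{ISZ21}, building on Makarychev, Makarychev and Razenshteyn~\cite{MMR19}, showed that a Wasserstein barycenter with $k$ support points can be computed after a random projection to $O(\log k)$ dimensions, however large the input is. They describe a solution by its weighted clusters and recover each center from its cluster. The projection then only has to behave well on most of the weight. We apply this idea to reprove the upper bound of \cite{CLS25}, and we prove that the dimension $\log k$ that it produces is the true statistical dimension of the problem.

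\subsection{Our Results}
Our main result determines \eqref{eq:minimax} for all values of the parameters. The case $k=1$ is mean estimation and is excluded.

\begin{theorem}\label{thm:main}
For all $n,d\ge1$ and $k\ge2$, with universal implied constants,
\[
\calE(n,k,d)\ \asymp\ k^{-2/d}\,\min\left\{1,\sqrt{\frac{k\min\{d,\log k\}}{n}}\right\}.
\]
\end{theorem}

In particular, if $d\ge\log k$ and $\eps$ is below a universal constant, then $\Theta(k\log k/\eps^2)$ samples are necessary and sufficient for excess risk $\eps$.

\textbf{The factor $\log k$ is necessary.}
Our main contribution is the lower bound (Theorem~\ref{thm:lower}). It improves that of \cite{BLL98} by a factor $\sqrt{\min\{d,\log k\}}$, and it holds for every learner and every $n$. In the earlier construction each center faces a bounded number of choices. We construct a distribution in $O(\log k)$ dimensions in which a constant fraction of the centers each choose among $k^{\Omega(1)}$ exactly optimal positions, and each choice changes the loss of $\Theta(\log k)$ atoms by a constant. The constant in the resulting bound is extremely small, and we have not tried to improve it.

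\textbf{The rate in low dimension.}
We prove the upper bound $O(\sqrt{d\,k^{1-4/d}/n})$ (Theorem~\ref{thm:low}), which improves that of \cite{BLL98} by a factor $k^{1/d}\sqrt{\log n}$. By our lower bound, both the exponent $1-4/d$ and the factor $d$ are optimal for $d\le\log k$.

\textbf{Reduction to $O(\log k)$ dimensions.}
For $d>\log k$, the upper bound in Theorem~\ref{thm:main} is the rate of \cite{CLS25}, and we do not claim it as new. We show that it follows in about a page from two random projections of weighted clusters (Theorem~\ref{thm:high}).

\textbf{Coresets.}
For a universal $\eps_0>0$, we show that $\eps_0$-coresets for $k$-means in $\R^d$ may need $\Omega(k\min\{d,\log k\})$ points (Theorem~\ref{thm:coreset}).

\subsection{Related Work}
\textbf{Learning rates.}
Linder~\cite{Lin00} proved the upper bound $O(\sqrt{kd/n})$, and Antos~\cite{Ant05} improved the constants and the range of the lower bound of \cite{BLL98}. Biau, Devroye and Lugosi~\cite{BDL08} gave the dimension-free bound $O(k/\sqrt n)$. Bounds of order $\sqrt{k/n}$ times powers of $\log k$ and $\log n$ appear in \cite{FMN16,AC21,BLST23}, and \cite{CLS25} removed all but one factor $\sqrt{\log k}$. Random projections were already used for this problem in \cite{BDL08,FMN16}, with a dimension that grows with $n$.

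\textbf{Coreset lower bounds.}
The bounds $\Omega(k/\eps^2)$ of \cite{CLSS22} and $\Omega(k/\eps^4)$, for $\eps\gtrsim k^{-1/4}$, of \cite{HLW24} have a strong dependence on $\eps$. Both are linear in $k$ when $\eps$ is fixed.

\textbf{Techniques.}
Eisenstat and Angluin~\cite{EA07} showed that taking $k$-fold unions can multiply the VC dimension by $k\log k$. Our lower bound exploits the same effect, but it needs a constant Euclidean margin and exact optimality. We obtain these from algebraic geometry codes. Finding many words of minimum weight by a pigeonhole argument in the class group follows Ashikhmin, Barg and Vl\u{a}du\c{t}~\cite{ABV01}. Passing to a popular coset follows Dumer, Micciancio and Sudan~\cite{DMS03}. The use of products of codewords goes back to \cite{CC88}. We certify optimality by the dual of the facility location linear program (see \cite{JV01}), and we find disjoint clusters with R\"odl's nibble~\cite{Rod85}.

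\section{Preliminaries}\label{sec:prelims}
\textbf{Notation.}
Logarithms are natural and $[m]=\{1,\dots,m\}$. The symbols $\lesssim$, $\asymp$, $O(\cdot)$ and $\Omega(\cdot)$ hide universal constants. We write $P_n$ for the empirical distribution of the sample, and $\sigma$ for a vector of independent uniform signs. A \emph{Gaussian projection} to $\R^m$ is an $m\times d$ matrix with independent $\mathcal N(0,1/m)$ entries.

\textbf{Weighted clusters.}
Let $S$ be a finite set of points with weights $w_z>0$, total weight $w(S)$ and centroid $\bar z$. Its cost is $\cost(S)=\sum_{z\in S}w_z\|z-\bar z\|^2$. For every point $c$,
\begin{equation}\label{eq:cost}
\sum_{z\in S}w_z\|z-c\|^2=\cost(S)+w(S)\|c-\bar z\|^2,\qquad
\cost(S)=\frac1{w(S)}\sum_{\{z,z'\}\subseteq S}w_zw_{z'}\|z-z'\|^2 .
\end{equation}
Consequently, if $j$ points have pairwise squared distances at least $2\beta$, then
\begin{equation}\label{eq:johnson}
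\text{their average squared distance to any point is at least }\beta(1-1/j).
\end{equation}

\textbf{Probabilistic tools.}
The first three facts below can be found in \cite{Ver18}. Symmetrization gives $\E\sup_f(P-P_n)f\le2\,\E\sup_f\frac1n\sum_i\sigma_if(x_i)$. Next, suppose that $F\subset\R^n$ has diameter at most $\Delta$ and covering numbers $N(\eps)$ in the norm $(\frac1n\sum_if_i^2)^{1/2}$. Dudley's inequality states that
\begin{equation}\label{eq:dudley}
\E\sup_{f\in F}\frac1n\sum_i\sigma_if_i\lesssim\frac1{\sqrt n}\int_0^\Delta\sqrt{\log N(\eps)}\,d\eps .
\end{equation}
For a Gaussian projection $G$ to $\R^m$, a standard Gaussian vector $g$ and a bounded set $V\subset\R^d$, the matrix deviation inequality states that
\begin{equation}\label{eq:deviation}
\E\sup_{v\in V}\bigl|\|Gv\|-\|v\|\bigr|\lesssim m^{-1/2}\,\E\sup_{v\in V}|\langle g,v\rangle| .
\end{equation}
Finally, let $Y$ be a sum of $D$ indicator functions of independent random variables, where each variable influences at most $r$ of the indicators. By \cite{GLSS15},
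\begin{equation}\label{eq:readr}
\Pr\bigl[|Y-\E Y|\ge t\bigr]\le2\exp\bigl(-2t^2/(rD)\bigr).
\end{equation}

\section{Learning in Low Dimension}\label{sec:low}
We begin with a bound that holds in every dimension and is optimal for $d\le\log k$.

\begin{theorem}\label{thm:low}
For all $n,d\ge1$ and $k\ge2$, we have $\calE(n,k,d)\lesssim k^{-2/d}\min\{1,\sqrt{kd/n}\}$.
\end{theorem}

The natural length scale is $\rho=k^{-1/d}$. At this scale a codebook, viewed as an unordered set, can be described with $O(kd)$ bits. Points within distance $O(\rho)$ of the codebook therefore contribute an error of order $\rho^2\sqrt{kd/n}$. To handle the other points, we note that some center of an optimal codebook can be removed at cost $O(\rho^2/k)$. Hence no new center can gain more than this amount, and regions far from the codebook have little mass. The learner also spends a few centers on a fixed net, which protects it against regions that the sample has missed. The proof is in Appendix~\ref{app:low}.

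\section{Reduction to $O(\log k)$ Dimensions}\label{sec:high}
We next replace $d$ by $\log k$.

\begin{theorem}[The rate of \cite{CLS25}]\label{thm:high}
For all $n,d\ge1$ and $k\ge2$, we have $\calE(n,k,d)\lesssim\sqrt{k\log k/n}$.
\end{theorem}

As in \cite{ISZ21}, we consider only centers that are recovered from weighted clusters. Let $\mu$ be the uniform distribution on a finite multiset in the unit ball, and define
\[
\calK_\tau=\Bigl\{\int x\,w\,d\mu:\ 0\le w\le\frac2\tau,\ \int w\,d\mu=1\Bigr\},\qquad
\calF_\tau=\{\ell_C:\ C\subseteq\calK_\tau,\ 1\le|C|\le k\}.
\]
The weights $w$ range over the same kind of capped simplex that appears in the robust Kirszbraun theorem of \cite{MMR19,ISZ21}.

\begin{lemma}\label{lem:projection}
For $0<\tau\le1/k$ and $0<\eps\le4$, the class $\calF_\tau$ can be covered in $L_2(\mu)$ by $N$ balls of radius $\eps$, where
\[
\log N\lesssim\frac{k\log(1/\tau)}{\eps}\,\log\frac8\eps .
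\]
\end{lemma}

The proof uses two Gaussian projections to dimension $m=O(t^{-2}\log(1/\tau))$, which does not depend on the number of points. The first locates the centroid of every heavy cluster to within distance $O(t)$. The second encodes the remaining displacement, and it determines the loss of most points up to $O(t^2)$. This is why the bound has $1/\eps$ in place of the usual $1/\eps^2$, and it makes the integral in \eqref{eq:dudley} converge. Clusters of small mass are added in layers. The details are in Appendix~\ref{app:high}.

\section{Optimality of the Dimension}\label{sec:lower}
We now state our main technical result.

\begin{theorem}\label{thm:lower}
For all $n,d\ge1$ and $k\ge2$, we have $\calE(n,k,d)\gtrsim k^{-2/d}\min\{1,\sqrt{k\min\{d,\log k\}/n}\}$.
\end{theorem}

We perturb the weights of a distribution that has many optimal codebooks. The perturbation tends to zero as $n$ grows, so these codebooks must be \emph{exactly} optimal. We certify this with prices. Given a finite set $Z\subset\R^d$ of \emph{atoms} with weights $w_z>0$ and prices $p_z\ge0$, let
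\[
\gain(S)=\sum_{z\in S}w_zp_z-\cost(S),\qquad
\Phi(c)=\sum_{z\in Z}w_z\bigl(p_z-\|z-c\|^2\bigr)_+ .
\]
By \eqref{eq:cost}, $\max_c\Phi(c)=\max_{S\subseteq Z}\gain(S)$.

\begin{definition}[Gadget]\label{def:gadget}
Let $K\ge1$. A \emph{$K$-gadget with $k_0$ clusters} consists of atoms $Z$ in the ball of radius $2$, prices in $[0,2]$, a number $\lambda>0$, and a nonempty set $T\subseteq Z$ of atoms of weight $1$, called \emph{tests}, with the following properties.
\begin{enumerate}
\item[(a)] $\Phi(c)\le\lambda$ for every point $c$. A cluster $S$ is called \emph{tight} if $\gain(S)=\lambda$.
\item[(b)] $w(Z)\le K|T|$.
\item[(c)] $\E_\sigma\min_{\calS}\sum_{z\in T}\sigma_ze_{\calS}(z)\le-|T|/K$. Here $\calS$ ranges over the partitions of $Z$ into exactly $k_0$ tight clusters, and $e_{\calS}(z)$ is the squared distance from $z$ to the centroid of its cluster.
\end{enumerate}
\end{definition}

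A gadget remains a gadget in any higher dimension. The next lemma shows that the number of tests per cluster plays the role of the dimension.

\begin{lemma}\label{lem:assouad}
If $\R^d$ contains a $K$-gadget with $k_0\le k$ clusters, then
\[
\calE(n,k,d)\gtrsim K^{-3}\,k^{-2/d}\min\Bigl\{1,\sqrt{k\,(|T|/k_0)/n}\Bigr\}.
\]
\end{lemma}

\begin{theorem}\label{thm:gadget}
There is a universal constant $K$ such that for every sufficiently large $L$ of the form $2^{10i+9}$, there is a $K$-gadget in dimension at most $KL$ with $k_0\le e^{KL}$ clusters and $|T|\ge k_0L/K$ tests.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:lower} and~\ref{thm:main}]
If $\min\{d,\log k\}$ exceeds a large constant, take the largest admissible $L$ with $KL\le\min\{d,\log k\}$ and apply Lemma~\ref{lem:assouad}.

Otherwise apply the lemma to $Z=T=\{-1,0,1\}\subset\R$ with $k_0=2$ and $p_z=\lambda=1/2$. Property (a) holds because $\cost(S)\ge(|S|-1)/2$. The two partitions into an adjacent pair and a singleton are tight, and they give $\frac14\E\min\{\sigma_{-1},\sigma_1\}=-\frac18$ in (c). So this is a $24$-gadget, and Theorem~\ref{thm:lower} follows.

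Since $k^{-2/d}\asymp1$ for $d\ge\log k$, Theorems~\ref{thm:low} and~\ref{thm:high} give the matching upper bound.
\end{proof}

We outline the proof of Theorem~\ref{thm:gadget} here and give it in full in Appendix~\ref{app:lower}. We start with a geometry on $e^{O(L)}$ points in which each line contains $s\approx L/100$ tests and each point lies on at least $2^{L/2}$ lines. Since $2^{L/2}\gg2^s$, a random half of the tests contains many disjoint lines. The optimum can place a center on each of them, while a learner that has seen few tests cannot find them.

The difficulty is to place this geometry in $O(L)$ dimensions so that no cluster is better than a line. A random projection would preserve costs only approximately, so we use an algebraic embedding. Its key property is that a code of distance greater than $L/2$ by a constant factor has a coset with exponentially many words of weight exactly $L/2$, and none of smaller weight. These words are the directions of the lines. Each line also contains a constant number of heavy \emph{anchors}, which rule out competing clusters. Tests on no chosen line are assigned to heavy \emph{hubs}, placed so that the cost of a hub is exactly linear in the number of its tests.

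\section{Coresets}\label{sec:coresets}
An \emph{$\eps$-coreset} of a finite set $Y\subset\R^d$ is a weighted subset of $Y$ whose total loss is within a factor $1\pm\eps$ of $\sum_{y\in Y}\ell_C(y)$ for every codebook $C$.

\begin{theorem}\label{thm:coreset}
There is a universal $\eps_0>0$ such that for all $k\ge2$ and $d\ge1$, there is a finite set in $\R^d$ all of whose $\eps_0$-coresets have $\Omega(k\min\{d,\log k\})$ points.
\end{theorem}

The proof, in Appendix~\ref{app:coreset}, finds a constant fraction of the tests on which codebooks realize every pattern of two fixed loss values.

\appendix

\section{Proofs for Section~\ref{sec:low}}\label{app:low}
For $0<r\le3$, the unit ball has an $r$-net of size at most $(3/r)^d$. We use this fact repeatedly.

\begin{lemma}\label{lem:stable}
Let $Q$ be a distribution on the unit ball, let $j\ge2$, and put $\lambda_j=128\,j^{-1-2/d}$. Let $C$ be an optimal $j$-center codebook for $Q$, contained in the ball. Then $\OPT_{j-1}(Q)\le\OPT_j(Q)+\lambda_j$, and $Q(\ell_C-\ell_{\{z\}})_+\le\lambda_j$ for every point $z$.
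\end{lemma}
\begin{proof}
We find $C^-\subseteq C$ with at most $j-1$ centers and $Q\ell_{C^-}\le Q\ell_C+\lambda_j$. This is trivial if $|C|<j$, so let $|C|=j$. Fewer than $j/2$ centers have a Voronoi cell of mass greater than $2/j$. Put $r=4(2/j)^{1/d}\le8j^{-1/d}$. By a volume bound, at most $(4/r)^d=j/2$ centers are farther than $r$ from all other centers. So some center has a cell of mass at most $2/j$ and another center within distance $r$. By optimality it is the centroid of its cell, unless the cell has mass zero. By \eqref{eq:cost}, removing it costs at most $2r^2/j\le\lambda_j$. This proves the first claim. The second follows from
\[
Q\ell_C\le Q\ell_{C^-\cup\{z\}}=Q\ell_{C^-}-Q(\ell_{C^-}-\ell_{\{z\}})_+\le Q\ell_C+\lambda_j-Q(\ell_C-\ell_{\{z\}})_+ .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:low}]
Let $\rho=k^{-1/d}$. A $3\rho$-net with at most $k$ points has risk at most $9\rho^2$, so we may assume $n\ge36kd$.

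\medskip\noindent\textbf{The learner.}
Let $r_*=\min\{2,\rho\sqrt{n/k}\}$. If $r_*=2$, put $C_1=\emptyset$. Otherwise $k\ge4$, and we let $C_1$ be an $r_*$-net with
\[
|C_1|\le k\bigl(3\sqrt{k/n}\bigr)^d\le3k\sqrt{k/n}\le k/2 .
\]
Let $C_2$ be an optimal codebook for $P_n$ with $k-|C_1|$ centers in the ball, and output $\hC=C_1\cup C_2$. Put $\lambda=1024\rho^2/k$, so that $\lambda_j\le\lambda$ for $j\ge k/2$. By Lemma~\ref{lem:stable},
\[
\E\,P_n\ell_{\hC}\le\OPT_{k-|C_1|}(P)\le\OPT_k(P)+|C_1|\lambda=\OPT_k(P)+O\bigl(\rho^2\sqrt{k/n}\bigr).
\]
Moreover $\ell_{\hC}\le r_*^2$ on the ball, and $P_n(\ell_{\hC}-\ell_{\{z\}})_+\le\lambda$ for all $z$. It remains to show that $\E(P-P_n)\ell_{\hC}\lesssim\rho^2\sqrt{kd/n}$.

Let $r_i=24\cdot2^i\rho$ and $\ell_{C,i}=\min\{\ell_C,4r_i^2\}-\min\{\ell_C,r_i^2\}$. Then
\[
\ell_{\hC}=\min\{\ell_{\hC},r_0^2\}+\sum_{i\ge0:\ r_i<r_*}\ell_{\hC,i}.
\]

\medskip\noindent\textbf{Covering codebooks.}
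Every codebook in the ball is within Hausdorff distance $u$ of a subset of size at most $k$ of a $u$-net. Let $H(u)$ be the logarithm of the number of such nonempty subsets. Then $H(u)\le kd\log(9\rho/u)$ for $u\le3\rho$, and $H(u)\le k(3\rho/u)^d\le3k\rho/u$ for $u\ge3\rho$. Hence
\begin{equation}\label{eq:H}
\int_0^{r_i}\sqrt{H(u)}\,du\lesssim2^{i/2}\rho\sqrt{kd}.
\end{equation}
Moving $C$ by $u$ in Hausdorff distance changes $\min\{\ell_C,r_0^2\}$ by at most $2r_0u$, and $\ell_{C,i}$ by at most $4r_iu$. By symmetrization, \eqref{eq:dudley} and \eqref{eq:H}, the term $\min\{\ell_{\hC},r_0^2\}$ contributes $O(\rho^2\sqrt{kd/n})$.

For each $i$, fix a partition of the ball into at most $(24/r_i)^d=k2^{-id}$ cells of diameter at most $r_i/4$. Call a cell $A$ \emph{light} if $P(A)\le4\lambda/r_i^2$, and \emph{heavy} otherwise.

\medskip\noindent\textbf{Heavy cells.}
Suppose $\ell_{\hC,i}(z)>0$ for some $z\in A$. Then $\ell_{\hC}-\ell_{\{z\}}\ge(3r_i/4)^2-(r_i/4)^2=r_i^2/2$ on $A$, so $P_n(A)\le2\lambda/r_i^2$. If $A$ is heavy, this implies $P_n(A)\le P(A)/2$, which has probability at most $e^{-nP(A)/8}$. A heavy cell therefore contributes at most $3r_i^2P(A)e^{-nP(A)/8}\lesssim r_i^2/n$ in expectation. Since $2^i\le\sqrt{n/k}$, the total over all heavy cells is
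\[
\lesssim\frac{\rho^2k}{n}\sum_i4^i2^{-id}\lesssim\rho^2\sqrt{k/n}.
\]

\medskip\noindent\textbf{Light cells, $d\ge2$.}
The union $V_i$ of the light cells of level $i$ is a deterministic set with $P(V_i)\lesssim2^{-i(d+2)}$. We have $\|f\one_{V_i}\|_{L_2(P_n)}\le\sqrt{P_n(V_i)}\,\|f\|_\infty$. By symmetrization, \eqref{eq:dudley}, \eqref{eq:H} and Jensen's inequality,
\[
\E\sup_C(P-P_n)(\ell_{C,i}\one_{V_i})\lesssim\sqrt{P(V_i)/n}\cdot r_i\cdot2^{i/2}\rho\sqrt{kd}\lesssim2^{-i(d-1)/2}\rho^2\sqrt{kd/n}.
\]
This is summable in $i$.

\medskip\noindent\textbf{Light cells, $d=1$.}
Take the cells to be the intervals that meet $[-1,1]$ in nested grids of mesh $|A|=r_i/4$. On $A$, the functions $\ell_{C,i}$ are $4r_i$-Lipschitz and bounded by $3r_i^2$. Such functions can be covered by $e^{O(1/\eps)}$ uniform balls of radius $\eps r_i^2$. By \eqref{eq:dudley}, the cell $A$ contributes $O(|A|^2\sqrt{P(A)/n})$.

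Let $A_0$ be a light cell that is maximal under inclusion. By Cauchy--Schwarz, the sum of $|A|^2\sqrt{P(A)}$ over its descendants at depth $h$ is at most $2^{-3h/2}|A_0|^2\sqrt{P(A_0)}\le2^{-3h/2}|A_0|\sqrt\lambda$. The maximal light cells are disjoint and have total length at most $3$. So all light cells together contribute $O(\sqrt{\lambda/n})=O(\rho^2\sqrt{k/n})$.
\end{proof}

\section{Proofs for Section~\ref{sec:high}}\label{app:high}
\begin{proof}[Proof of Lemma~\ref{lem:projection}]
Let $0<t\le1$ and $m=\lceil K_1t^{-2}\log(1/\tau)\rceil$, where $K_1$ is a large constant.

\medskip\noindent\textbf{First projection.}
For $v\in\calK_\tau$ and $\beta>0$, Jensen's inequality gives $e^{\beta\langle g,v\rangle}\le\frac2\tau\int e^{\beta\langle g,x\rangle}d\mu$. Hence $\E\sup_{v\in\calK_\tau}\langle g,v\rangle\le\beta^{-1}\log(2/\tau)+\beta/2$, which equals $\sqrt{2\log(2/\tau)}$ for the best $\beta$. By \eqref{eq:deviation} for $\calK_\tau-\calK_\tau$, some linear map $G$ to $\R^m$ changes every distance in $\calK_\tau$ by at most $t$. Split $G\calK_\tau$, which has diameter at most $3$, into $(2/t)^{O(m)}$ sets of diameter at most $t$. Their preimages split $\calK_\tau$ into parts of diameter at most $2t$. Fix one reference point in each part.

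\medskip\noindent\textbf{Second projection.}
List a codebook $C\subseteq\calK_\tau$ as $c_1,\dots,c_k$, with repetitions if necessary. Write $c_j=b_j+u_j$, where $b_j$ is a reference point and $\|u_j\|\le2t$. Let $G'$ be a Gaussian projection to $\R^m$. The \emph{description} of $C$ lists, for each $j$, the point $b_j$, the multiple $\beta_j$ of $t^2$ nearest to $\|c_j\|^2$, and the point $y_j$ nearest to $G'u_j$ in a fixed $t^2$-net of the ball of radius $4t$ in $\R^m$. There are $M=(2/t)^{O(km)}$ descriptions. Together with $G'$, a description determines the function
\[
\tilde\ell(x)=\min_j\bigl(\|x\|^2-2\langle x,b_j\rangle+\beta_j-2\langle G'x,y_j\rangle\bigr).
\]
Since $m\ge K_1\log k$, with probability at least $0.9$ we have $\|G'u_j\|\le4t$ for all $j$. In that case
\[
|\ell_C(x)-\tilde\ell(x)|\le t^2+2t^2\|G'x\|+2\max_j\bigl|\langle G'x,G'u_j\rangle-\langle x,u_j\rangle\bigr| .
\]
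Each difference in the maximum is an average of $m$ independent centered variables of subexponential norm $O(t)$. By Bernstein's inequality, the maximum has second moment $O(t^2\log k/m)=O(t^4)$. Integrate over $x$ and apply Markov's inequality. For each fixed $C$, with probability at least $1/2$ we get $\|\ell_C-\tilde\ell\|_{L_2(\mu)}\le K_2t^2$, where $K_2\ge2$ is a constant.

Now take a finite subset of $\calF_\tau$ with pairwise distances greater than $2K_2t^2$. Some $G'$ succeeds for at least half of its members, and these members have distinct descriptions. So the subset has at most $2M$ members. A maximal such subset is a cover, and we set $t^2=\eps/(2K_2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:high}]
Let $\hC$ minimize $P_n\ell_C$. Assign each sample to a nearest center and discard unused centers. Each center is then the centroid of its cluster. Let $P'_n$ be the empirical distribution of an independent sample, and let $\mu$ be uniform on all $2n$ points. Since $\E P_n\ell_{\hC}\le\OPT_k(P)$, it suffices to bound $\E(P'_n-P_n)\ell_{\hC}$.

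For $i\ge0$ let $\tau_i=k^{-2^i}$, and let $C_i$ be the set of centers whose clusters have $P_n$-mass at least $\tau_i$. Then $\emptyset\ne C_i\subseteq\calK_{\tau_i}$, and $C_i=\hC$ for large $i$. With $\psi_i=\ell_{C_i}-\ell_{C_{i+1}}$,
\[
(P'_n-P_n)\ell_{\hC}=(P'_n-P_n)\ell_{C_0}+\sum_{i\ge0}(P_n-P'_n)\psi_i .
\]
We have $0\le\psi_i\le4$, and $\psi_i$ vanishes at the samples assigned to $C_i$. So $P_n\psi_i\le4k\tau_i$. If the $i$-th term of the sum is positive, then also $P'_n\psi_i\le4k\tau_i$, and $\psi_i$ belongs to
\[
\Psi_i=\bigl\{\psi\in\calF_{\tau_{i+1}}-\calF_{\tau_{i+1}}:\ \|\psi\|_{L_2(\mu)}\le4\sqrt{k\tau_i}\bigr\}.
\]
Since $0\in\Psi_i$, the $i$-th term is always at most $\sup_{\psi\in\Psi_i}(P_n-P'_n)\psi$.

The class $\Psi_i$ depends only on $\mu$. We may therefore swap corresponding points of the two samples at random and apply \eqref{eq:dudley} to the swaps. By Lemma~\ref{lem:projection},
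\[
\E\sup_{\psi\in\Psi_i}(P_n-P'_n)\psi\lesssim\sqrt{\frac{2^ik\log k}{n}}\int_0^{4\sqrt{k\tau_i}}\sqrt{\frac{\log(16/\eps)}\eps}\,d\eps\lesssim2^{i/2}(k\tau_i)^{1/8}\sqrt{\frac{k\log k}n}.
\]
This is summable because $k\tau_i\le2^{1-2^i}$. The same argument for the class $\calF_{\tau_0}$ bounds $\E(P'_n-P_n)\ell_{C_0}$.
\end{proof}

\section{Proofs for Section~\ref{sec:lower}}\label{app:lower}
We first prove Lemma~\ref{lem:assouad}. For Theorem~\ref{thm:gadget}, we then construct the codes (Lemma~\ref{lem:codes}) and the geometry (Lemma~\ref{lem:geometry}), verify the prices (Lemma~\ref{lem:prices}), and find disjoint lines (Lemma~\ref{lem:lines}).

\subsection{From gadgets to lower bounds}
\begin{proof}[Proof of Lemma~\ref{lem:assouad}]
By a volume bound, the ball of radius $8k^{1/d}$ contains $k$ sites at pairwise distances at least $8$. Put copies of the gadget at $\lfloor k/k_0\rfloor$ sites. At each of $k\bmod k_0$ further sites, put one atom of weight $\lambda$ and price $1$, which forms a tight cluster. These extra atoms have total weight less than $k_0\lambda\le\sum_{z\in Z}w_zp_z\le2w(Z)$.

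Let $Z^*$ be the set of all atoms and $T^*$ the set of all tests, and put $M=|T^*|\ge k|T|/(2k_0)$. Then $w(Z^*)\le3KM$. Property (a) holds for $Z^*$, because all positive terms of $\Phi(c)$ come from one site. Property (c) holds with $k$ clusters, by adding over the copies. The atoms lie in the ball of radius $10k^{1/d}$, so rescaling to the unit ball will cost a factor $k^{-2/d}/100$.

Let $V=\sum_{z\in Z^*}w_zp_z-\lambda k$. Every partition into $k$ tight clusters has cost $V$. For a codebook $C$, put $\bar\ell_C(z)=\min\{\ell_C(z),p_z\}\in[0,2]$. Then
\begin{equation}\label{eq:dual}
\sum_{z\in Z^*}w_z\bar\ell_C(z)\ge\sum_{z\in Z^*}w_zp_z-\sum_{c\in C}\Phi(c)\ge V .
\end{equation}

We now use Assouad's method. Let $\eps=\frac1{6K}\min\{1,\sqrt{M/n}\}$. Change the weight of each test $z$ to $1+\eps\sigma_z$, and let $P_\sigma$ be the normalized distribution. By (c), the unnormalized optimal cost is at most $V-\eps M/K$ on average over $\sigma$.

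Fix a test $z$ and all signs except $\sigma_z$, and let $\omega\ge(M-1)/2$ be the weight of the other atoms. The $\chi^2$-divergence of the distribution with $\sigma_z=1$ from the one with $\sigma_z=-1$ is
\[
\frac{4\eps^2\omega}{(1-\eps)(\omega+1+\eps)^2}\le\frac{16\eps^2}M .
\]
By Pinsker's inequality, the two laws of the sample are within total variation distance $3\eps\sqrt{n/M}\le1/(2K)$. Hence $|\E\,\sigma_z\bar\ell_{\hC}(z)|\le1/(2K)$ for every learner. By \eqref{eq:dual}, the expected unnormalized cost of $\hC$ is at least $V-\eps M/(2K)$.

The unnormalized excess cost is thus nonnegative and has mean at least $\eps M/(2K)$. The normalizing weight is at most $4KM$. So the expected excess risk is at least $\eps/(8K^2)$ for some $\sigma$, and rescaling completes the proof.
\end{proof}

\subsection{The codes}
For the rest of the paper we fix
\[
q=2^{20},\quad\gamma=2^{-8},\quad J=\frac4\gamma,\quad\delta=\frac1{2J^2},\quad\eta=\frac\delta8,\quad\pi=1+\frac1J+\delta .
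\]
Note that $\pi\le1+\gamma/2$. Let $L=2^{10i+9}$ be large, and let $s$ be the largest multiple of $q$ with $s+J\le L/100$. For a word $y$ of length $L$, let $|y|$ be the number of its nonzero symbols \emph{divided by $L/2$}. Words in $\F_q^L$ are multiplied coordinatewise, and $\one$ is the all-ones word.

\begin{lemma}\label{lem:codes}
There are linear codes $U\subseteq U^+\subseteq\F_q^L$, sets $\calA,X\subseteq\F_q^L$ and a word $f\in\calA$ such that:
\begin{enumerate}
\item[(1)] $|u|\ge1+\gamma$ for every nonzero $u\in U^+$, and $|a|\ge1$ for every $a\in f+U$;
\item[(2)] $\calA\subseteq f+U$ has at least $2^{L/2}$ elements, and $|a|=1$ for every $a\in\calA$;
\item[(3)] $X$ has $s$ elements and is closed under adding constant words;
\item[(4)] $xU\subseteq U^+$ and $x(a-f)\in U$ for all $x\in X$ and $a\in\calA$;
\item[(5)] for distinct $x,x'\in X$, we have $|x-x'|\ge2-2\gamma$, and $|y|\ge1-2\gamma$ for all $y\in(x-x')f+U$.
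\end{enumerate}
\end{lemma}
\begin{proof}
Let $g=2^{10i}=\gamma L/2$. The tower of Garcia and Stichtenoth~\cite{GS96} provides a curve over $\F_q$ of genus at most $g$ with at least $(\sqrt q-1)g\ge L+1$ rational points. Fix distinct rational points $P_0,\dots,P_L$.

We use the following standard facts about Riemann--Roch spaces~\cite{Sti09}. We have $\calL(D)\calL(D')\subseteq\calL(D+D')$ and $\dim\calL(D)\ge\deg D+1-g$, and $\calL(D-jP_0)$ has codimension at most $j$ in $\calL(D)$. If the support of $D$ avoids $P_1,\dots,P_L$, then a nonzero function in $\calL(D)$ vanishes at no more than $\deg D$ of these points. Every divisor class contains a divisor with such a support. Finally, the number of classes of a given degree is at most $(1+\sqrt q)^{2g}\le q^{2g}$.

Consider the divisors $D_S=\sum_{t\in S}P_t$ with $S\subset[L]$ of size $L/2$. At least $\binom L{L/2}q^{-2g}$ of them lie in one class. Choose $D$ in this class with support avoiding $P_1,\dots,P_L$. For each $D_S$ in the class, choose $a_S\in\calL(D)$ with divisor $D_S-D$. It vanishes at $P_t$, for $t\in[L]$, exactly when $t\in S$. Let $\calA$ consist of the functions $a_S$ in the most popular coset of $\calL(D-5gP_0)$. Their number is at least
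\[
\binom L{L/2}q^{-7g}\ge\frac{2^{L-140L/512}}{L+1}\ge2^{L/2}.
\]
Pick any $f\in\calA$. Let $U=\calL(D-3gP_0)$ and $U^+=\calL(D-gP_0)$. Let $X$ be a union of $s/q$ cosets of the constants in $\calL(2gP_0)$, which has at least $q^{g+1}$ elements.

We identify each function with its word of values at $P_1,\dots,P_L$. This is injective on each space used, as all degrees are less than $L$. Items (2)--(4) are immediate. The zero count gives the first part of (1). It follows that $f\notin U$, so $f+U$ consists of nonzero elements of $\calL(D)$, which gives the second part.

In (5), the function $x-x'$ has at most $2g=\gamma L$ zeros. The function $(x-x')f$ is nonzero and its word has $|(x-x')f|\le1$, so it is not in $U$. Hence $(x-x')f+U$ consists of nonzero elements of $\calL(D+2gP_0)$, which have at most $L/2+2g$ zeros.
\end{proof}

\subsection{The geometry}
We work in $(\F_q^L)^{J+2}$. An element has $J+2$ \emph{components} in $\F_q^L$. We also view it as a word of length $L$ over the alphabet $\F_q^{J+2}$, and $|\cdot|$ refers to this view. There are $J$ \emph{anchor types} $i\in[J]$ and $s$ \emph{test types} $x\in X$. Let $v_i$ have $i$-th component $\one$ and all other components zero, and let $v_x=(0,\dots,0,\one,x)$. The \emph{points} of type $\alpha$ are the elements of
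\[
Y_\alpha=fv_\alpha+U^{J+2}.
\]
Let $N$ be the common size of these sets. For $a\in\calA$ and $b\in U^{J+2}$, the \emph{line} $(a,b)$ consists of the words $b+av_\alpha$, one for each type $\alpha$.

By (2) and (4), $b+av_\alpha\in Y_\alpha$, and each point lies on exactly one line of each direction $a\in\calA$. By (1) and (5), $(x-x')(a-a')\ne0$ for distinct $x,x'\in X$ and distinct $a,a'\in\calA$. So $a(v_\alpha-v_{\alpha'})$ determines $a$ whenever $\alpha\ne\alpha'$, and two lines share at most one point.

\begin{lemma}\label{lem:geometry}
Let $y$ and $y'$ be distinct points.
\begin{enumerate}
\item[(i)] If they have the same type, then $|y-y'|\ge1+\gamma$.
\item[(ii)] If one of them is an anchor, then $|y-y'|\ge1$. In all cases $|y-y'|\ge1-2\gamma$.
\item[(iii)] Suppose a set of points contains at least two anchors, and each of its anchors is at distance less than $1+\gamma$ from every other point of the set. Then there are $a\in f+U$ and a word $b$ such that each point of type $\alpha$ in the set equals $b+av_\alpha$. Any two of the anchors determine $a$ and $b$.
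\end{enumerate}
\end{lemma}
\begin{proof}
In (i), some component of $y-y'$ is a nonzero element of $U$. For points of different types, some component lies in $\pm(f+U)$ if one of them is an anchor, and in $(x-x')f+U$ otherwise. This gives (ii), and also shows that the sets $Y_\alpha$ are disjoint.

For (iii), first let $y\in Y_i$ be an anchor and let $y'\in Y_\alpha$ be another point with $|y-y'|<1+\gamma$. Then $\alpha\ne i$ by (i). Let $a\in f+U$ be the $i$-th component of $y-y'$. By (4),
\[
y-y'-a(v_i-v_\alpha)\in(f-a)(v_i-v_\alpha)+U^{J+2}\subseteq(U^+)^{J+2}.
\]
The support of this word is contained in that of $y-y'$, so the word is zero by (1). Thus $y-y'=a(v_i-v_\alpha)$.

Now fix two anchors $y_1\in Y_i$ and $y_2\in Y_{i'}$ of the set, and let $y\in Y_\alpha$ be a third point of it. We have shown that
\[
y_1-y_2=a(v_i-v_{i'}),\qquad y_1-y=a'(v_i-v_\alpha),\qquad y_2-y=a''(v_{i'}-v_\alpha).
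\]
Comparing $i$-th components gives $a'=a$. So the claim holds with $b=y_1-av_i$.
\end{proof}

\subsection{The gadget and its prices}
Map a word $y$ to $\phi(y)=\sqrt{2/L}\sum_{t=1}^Le_{t,y_t}\in\R^{Lq^{J+2}}$, where the $e_{t,\xi}$ are orthonormal. Then
\[
\|\phi(y)\|^2=2,\qquad\|\phi(y)-\phi(y')\|^2=2|y-y'| .
\]
Let $e_0,\dots,e_s$ be an orthonormal basis of a further space $\R^{s+1}$. Put $W=5s/(\gamma\eta^2)$ and $H=100W$. The atoms are as follows.
\begin{itemize}
\item For each point $y$ and each \emph{layer} $u\in[s]$, there is an atom $(\phi(y),\sqrt\pi\,e_u)$. If $y$ is a test, the atom has weight $1$ and price $\pi$. If $y$ is an anchor, it has weight $W$ and price $1-\theta$.
\item For each test point $y$, there is a \emph{hub} $(\phi(y),\sqrt{\pi/H}\,e_0)$ with weight $H$ and price $\lambda/H$.
\end{itemize}
Here $\lambda=W(1-\theta)$, and $\theta\in[0,1/2]$ is chosen below. The set $T$ of test atoms has size $s^2N$. We use three kinds of tight clusters.

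\medskip\noindent\textbf{Singletons.} A single anchor is tight by the definition of $\lambda$.

\medskip\noindent\textbf{Stars.} A star consists of the hub of $y$ and $t\ge0$ of the $s$ atoms with word $y$. Its cost is
\[
(\pi+t\pi)-\frac{H\pi+t\pi}{H+t}=t\pi,
\]
so it is tight. Each of its tests is at squared distance $\pi-\pi/(H+t)\in[\pi-2/H,\pi]$ from its centroid.

\medskip\noindent\textbf{Lines.} For any $a\in\F_q^L$ and any $b$, place the $J+s$ words $b+av_\alpha$ in one layer, with weight $W$ for anchor types and weight $1$ for test types. The cost of this cluster is a sum over the positions $t\in[L]$. If $a_t=0$, all symbols agree and the position contributes nothing. If $a_t\ne0$, the anchors have $J$ distinct symbols, and by (3) the tests take $q$ further symbols, each $s/q$ times. So the cost equals $|a|\Lambda$, where $\Lambda$ does not depend on $a$ or $b$.

In this cluster, every pair that includes an anchor has squared distance $2|a|$. By \eqref{eq:cost}, the anchors alone have cost $(J-1)W|a|$, and
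\begin{equation}\label{eq:virtual}
\text{each test is at squared distance }|a|(1+1/J)\text{ from the centroid of the anchors.}
\end{equation}
Hence $(J-1)W\le\Lambda\le(J-1)W+s(1+1/J)$. We define $\theta$ by
\begin{equation}\label{eq:theta}
JW(1-\theta)+s\pi-\Lambda=W(1-\theta).
\end{equation}
Then $0\le\theta\le s\pi/((J-1)W)\le1/2$, and every line in every layer is tight. The centroid of a line is within distance $2s/W\le\eta$ of the centroid of its anchors. So each test of a line is at squared distance at most $1+1/J+4\eta=\pi-\delta/2$ from the centroid of the line.

\begin{lemma}\label{lem:prices}
We have $\Phi(c)\le\lambda$ for every point $c$.
\end{lemma}
\begin{proof}
Say that $c$ \emph{captures} an atom $z$ if $\|z-c\|^2<p_z$.

\medskip\noindent\textbf{Step 1: hubs.}
Suppose that $c$ captures the hub of $y$. Its price is at most $1/100$, so every captured atom is within distance $0.1+\sqrt\pi<1.2$ of this hub. By Lemma~\ref{lem:geometry}(ii), an atom with a word other than $y$ is at squared distance at least $2-4\gamma>1.44$ from the hub. So the captured atoms form a star, and $\Phi(c)\le\lambda$. From now on we assume that no hub is captured.

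\medskip\noindent\textbf{Step 2: tests contribute at most $\eta^2W$.}
Write $c=(c',c'')$. By \eqref{eq:johnson}, at most one layer $u$ has $\|c''-\sqrt\pi e_u\|^2<\pi/2$. If $c$ captures $j$ tests of one type in that layer, then $(1+\gamma)(1-1/j)\le\pi\le1+\gamma/2$ by Lemma~\ref{lem:geometry}(i) and \eqref{eq:johnson}. So $j\le3/\gamma$. In any other layer, the captured tests satisfy $\|\phi(y)-c'\|^2<\pi/2$. By Lemma~\ref{lem:geometry}(ii) and \eqref{eq:johnson}, there are at most two of them. Altogether at most $4s/\gamma$ tests are captured, and they contribute at most $5s/\gamma=\eta^2W$.

\medskip\noindent\textbf{Step 3: exactly $J$ anchors.}
Suppose for contradiction that $\Phi(c)>\lambda$. Let $z_1,\dots,z_j$ be the captured anchors. By Step 2, $j\ge1$. Let $\bar z$ be their centroid and put
\[
\xi=\frac1j\sum_{i<i'}\bigl(\|z_i-z_{i'}\|^2-2\bigr).
\]
Every term of this sum is nonnegative. It is at least $2/J$ if the two anchors have the same type or lie in different layers. By \eqref{eq:cost}, the anchors contribute
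\[
\lambda-W\bigl((j-1)\theta+\xi+j\|c-\bar z\|^2\bigr)
\]
to $\Phi(c)$. Hence some test is captured, and by Step 2 we have $\xi<\eta^2$ and $\|c-\bar z\|<\eta$.

If $j>J$, then at least $j-J$ pairs have the same type. This gives $\xi\ge2/(J(J+1))>\eta^2$, which is impossible. So $j\le J$.

Now let $z$ be any captured test. Then $\|z-\bar z\|^2\le(\sqrt\pi+\eta)^2\le\pi+3\eta$. By \eqref{eq:cost}, $\|z-\bar z\|^2=\frac1j\sum_i\|z-z_i\|^2-(j-1+\xi)/j$. Therefore
\begin{equation}\label{eq:key}
\frac1j+\frac1j\sum_{i=1}^j\bigl(\|z-z_i\|^2-2\bigr)\le\frac1J+\delta+4\eta<\frac1J+\frac1{J^2}<\frac1{J-1}.
\end{equation}
The terms of this sum are also nonnegative, so $j=J$.

\medskip\noindent\textbf{Step 4: comparison with a line.}
By \eqref{eq:key}, every captured test is at squared distance less than $2+1/J$ from every captured anchor. The same holds for two captured anchors, because $J\xi<1/J$. So all captured atoms lie in one layer, and Lemma~\ref{lem:geometry}(iii) applies. Their words have the form $b+av_\alpha$ with $a\in f+U$, and $\xi=(J-1)(|a|-1)$ gives $1\le|a|\le1+\eta^2$.

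Consider the positions in this layer of all $s$ words $b+av_x$, whether or not they are atoms. By \eqref{eq:virtual} and $\|c-\bar z\|<\eta$, each is at squared distance at most $1+1/J+4\eta<\pi$ from $c$. Adding the missing ones to the captured set, with weight $1$ and price $\pi$, can therefore only increase the sum that defines $\Phi(c)$. The completed cluster has cost $|a|\Lambda\ge\Lambda$. By \eqref{eq:theta},
\[
\Phi(c)\le JW(1-\theta)+s\pi-|a|\Lambda\le\lambda,
\]
a contradiction.
\end{proof}

\subsection{Disjoint lines}
A hypergraph is \emph{linear} if two edges share at most one vertex. We include a proof of the following form of the nibble, because the size of our edges grows with $L$.

\begin{lemma}\label{lem:nibble}
Fix $K$, let $L$ be sufficiently large, and let $2\le r\le L/100$. Consider a linear $r$-uniform hypergraph on $M\le e^{KL}$ vertices in which all degrees lie in $(1\pm e^{-L/20})D$, where $D\ge e^{L/4}$. Then it has at least $M/(100r)$ disjoint edges.
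\end{lemma}
\begin{proof}
For $0\le i\le r$ put $\zeta_i=10^ie^{-L/20}$, so that $\zeta_i\le e^{-L/40}$. We prove the following by downward induction on $i$: if all degrees lie in $(1\pm\zeta_i)D$ with $D\ge e^{L/4-i}$, then there are at least $(r-i)M/(100r^2)$ disjoint edges. The case $i=r$ is trivial, and the case $i=0$ is the lemma.

Let $i<r$ and $\zeta=\zeta_i$. Select each edge independently with probability $p=1/(rD)$. Delete all vertices of selected edges, together with the edges through them, and let $M'$ be the number of remaining vertices. Let $I$ be the number of selected edges that meet no other selected edge. Then
\[
\E M'\ge(1-2/r)M,\qquad\E I\ge\frac{(1-\zeta)DM}{r}\,p\,(1-p)^{r(1+\zeta)D}\ge\frac M{20r^2}.
\]

For a vertex $v$, let $d'(v)$ count the edges through $v$ that meet no selected edge avoiding $v$. If $v$ remains, this is its new degree. By linearity, an edge $e\ni v$ meets exactly $\sum_{u\in e\setminus\{v\}}(\deg u-1)$ edges that avoid $v$, and this number is within $2r\zeta D$ of $(r-1)D$. Hence $\E d'(v)\in(1\pm5\zeta)D'$, where $D'=D(1-p)^{(r-1)D}\ge D/e$. Again by linearity, an edge that avoids $v$ meets at most $r$ edges through $v$. By \eqref{eq:readr},
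\[
\Pr\bigl[|d'(v)-\E d'(v)|\ge\zeta D'\bigr]\le2\exp\bigl(-\Omega(\zeta^2D/r)\bigr)\le\exp(-e^{L/10}).
\]
So with probability at least $1-1/(100r)$, all remaining degrees lie in $(1\pm\zeta_{i+1})D'$. Call such an outcome good.

The variable $Q=I+(r-i-1)M'/(100r^2)$ is at most $2M/r$, and its mean is at least $(r-i+2)M/(100r^2)$. So some good outcome has $Q\ge(r-i)M/(100r^2)$. For this outcome, take the $I$ isolated edges and apply the induction hypothesis to the remaining hypergraph.
\end{proof}

\begin{lemma}\label{lem:lines}
Give the test atoms independent uniform signs. With probability $1-o(1)$ as $L\to\infty$, every layer contains $\lceil N/400\rceil$ disjoint lines all of whose tests are positive.
\end{lemma}
\begin{proof}
Fix a layer and put $r=s+J$. Keep the positive tests, and keep each anchor independently with probability $1/2$. Keep a line if all its atoms are kept. The lines through an atom are otherwise disjoint. So the degree of a kept atom is binomial, with the same mean $D\ge2^{L/2-r}\ge e^{L/4}$ for all atoms. The layer has $rN=e^{O(L)}$ atoms. By Chernoff's bound, with probability $1-o(1/s)$ all degrees lie in $(1\pm e^{-L/20})D$ and at least $rN/4$ atoms are kept. Apply Lemma~\ref{lem:nibble} and take a union bound over the layers.
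\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gadget}]
Let $\nu=s\lceil N/400\rceil$. Any $\nu$ disjoint lines, taken from any layers, extend to a partition $\calS$ of all atoms: make each remaining anchor a singleton, and put each remaining test in the star of its hub. All these clusters are tight, and their number is always
\[
k_0=\nu+(sJN-J\nu)+sN\le(J+1)sN .
\]
Thus $k_0=e^{O(L)}$ and $|T|/k_0\ge s/(J+1)=\Omega(L)$. The dimension is $Lq^{J+2}+s+1=O(L)$. Every atom has squared norm at most $2+\pi\le4$, and every price is at most $2$. Property (a) is Lemma~\ref{lem:prices}. The total weight is $s^2N+sJNW+sNH=O(|T|)$, which is (b).

For (c), we may replace $e_{\calS}(z)$ by $e_{\calS}(z)-\pi$, because the signs have mean zero. On the event of Lemma~\ref{lem:lines}, choose $\nu$ disjoint lines with positive tests. They cover $\nu s\ge|T|/400$ tests, so
\[
\sum_{z\in T}\sigma_z\bigl(e_{\calS}(z)-\pi\bigr)\le-\frac\delta2\cdot\frac{|T|}{400}+\frac{2|T|}H .
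\]
Off this event, choose any $\nu$ disjoint lines. The sum is then at most $2|T|$. Since $H\to\infty$, the expectation is at most $-\delta|T|/1000$ for large $L$.
\end{proof}

\section{Proofs for Section~\ref{sec:coresets}}\label{app:coreset}
\begin{proof}[Proof of Theorem~\ref{thm:coreset}]
A coreset of a set of $k$ points must contain all of them. This settles the case where $\min\{d,\log k\}$ is bounded. Otherwise, take the gadget of Appendix~\ref{app:lower} with $L\asymp\min\{d,\log k\}$, as in the proof of Theorem~\ref{thm:lower}.

Given $\nu$ disjoint lines, form the codebook that consists of all hubs and, for each of the lines, the centroid of its anchors. It has at most $k_0$ centers. Every test is at squared distance $\beta_1=\pi(1+1/H)$ from its nearest hub. By \eqref{eq:virtual}, a test on a chosen line is at squared distance $\beta_0=1+1/J\le\beta_1-\delta$ from the center of that line. By Lemma~\ref{lem:geometry}(iii), a test off the line is at squared distance at least $2+2\gamma$ from all but at most one of the line's anchors. By Lemma~\ref{lem:geometry}(ii) and \eqref{eq:cost}, its squared distance to the center is then at least $1+1/J+\gamma\ge\beta_1$. So the loss is $\beta_0$ on the tests covered by the lines and $\beta_1$ on all other tests.

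Let $\mathcal U$ be the family of all covered sets. By Lemma~\ref{lem:lines}, for large $L$,
\[
\frac{|T|}{500}\le\E\max_{A\in\mathcal U}\sum_{z\in A}\sigma_z\le\sqrt{2|T|\log|\mathcal U|}.
\]
Hence $\log|\mathcal U|=\Omega(|T|)$. By the Sauer--Shelah lemma, $\mathcal U$ shatters a set $T'$ of $\Omega(|T|)$ tests. Let $Y$ be the union of $\lfloor k/k_0\rfloor$ distant translates of $T'$. Then $|Y|=\Omega(kL)$, and every function from $Y$ to $\{\beta_0,\beta_1\}$ is the loss of some codebook.

Suppose that a coreset contains at most half of $Y$. Consider one codebook with loss $\beta_1$ everywhere, and another with loss $\beta_1$ on the coreset and $\beta_0$ elsewhere. The coreset gives them the same cost. On $Y$, the cost of the second is at most $1-\delta/4$ times the cost of the first. This is impossible for $\eps_0=\delta/10$.
\end{proof}

\end{document}
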